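\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal{B}}

\title[Divergence of geodesic rays without conjugate points]{Divergence of geodesic rays for metrics without conjugate points on hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Green's problem of whether two geodesic rays leaving the same point must diverge in the universal cover of a closed manifold without conjugate points. We prove that they do for every metric without conjugate points on a closed hyperbolic three-manifold, so that all these metrics satisfy the uniform visibility axiom. In every dimension, and with no assumption on the fundamental group, we show that divergence holds at almost every vector, for every invariant probability measure. It follows that the geodesic flow is topologically transitive whenever the fundamental group is Gromov hyperbolic.
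\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Manifolds without conjugate points are a classical testing ground for how much of the dynamics of negative curvature survives when the curvature may change sign (see Morse and Hedlund \cite{MH} and Eberlein \cite{Eb72}). In the universal cover of such a manifold, two geodesic rays leaving the same point never meet again. The manifold has the \emph{divergence property} if the distance between any two such rays tends to infinity. This is what allows the directions at a point to be treated as points at infinity (Section 2 contains the definitions).

Green proved the divergence property for surfaces \cite{Gr54,Gr56}. The argument proposed in \cite{Gr56} for higher dimensions is incomplete, and the problem has remained open in every dimension greater than two (see \cite{Ru03} and \cite[\S 2.1]{CKW}). Divergence is known under extra hypotheses on Jacobi fields, which hold for instance when there are no focal points \cite{EOS}. Without such hypotheses, Ruggiero \cite{Ru08} showed that a ray crossing the axis of a deck transformation diverges from that axis. The difficulty is a lack of uniformity. Each nontrivial Jacobi field that vanishes at a point tends to infinity in norm, but comparing two rays requires control of a whole family of such fields at once. Uniformity cannot be taken for granted here: even on surfaces the Green bundles may be discontinuous \cite{BBB} and the flat strip theorem may fail \cite{Burns}.

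The problem is especially relevant when the fundamental group is Gromov hyperbolic, as happens when the manifold carries some other metric of negative curvature. In this case the divergence property is equivalent to the uniform visibility axiom \cite{Eb72,Ru03}, so it is exactly what is needed to pass visibility from one metric to the other. One of these two properties is assumed in the higher dimensional results on measures of maximal entropy of Climenhaga, Knieper and War \cite{CKW}, Mamani and Ruggiero \cite{MR}, Wu \cite{Wu} and Knieper \cite{Kn}. Our first result settles this case of Green's problem in dimension three.

\begin{mainthm}\label{thmThree}
Let $M$ be a closed three-dimensional Riemannian manifold without conjugate points whose fundamental group is Gromov hyperbolic. Then:
\begin{enumerate}
\item the Busemann functions of two asymptotic rays differ by a constant,
\item $M$ has the divergence property, and
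\item $M$ satisfies the uniform visibility axiom.
\end{enumerate}
\end{mainthm}

This applies to every metric without conjugate points on every closed hyperbolic three-manifold. For these metrics, the divergence or visibility hypothesis can be deleted from the results of \cite{CKW,MR,Wu,Kn}. Their other hypotheses, such as entropy gaps, are not addressed here.

In arbitrary dimension we obtain divergence along typical geodesics. Call a unit vector \emph{divergent} if its ray diverges from every other ray with the same initial point.

\begin{mainthm}\label{thmTypical}
Let $M$ be a closed Riemannian manifold without conjugate points. The divergent vectors have full measure for every Borel probability measure invariant under the geodesic flow. In particular, they are dense in the unit tangent bundle.
\end{mainthm}

The case of a measure carried by a closed geodesic is the theorem of \cite{Ru08}. Eberlein \cite{Eb72} deduced topological transitivity from uniform visibility, and Theorem \ref{thmTypical} is enough to reach the same conclusion from a condition on the fundamental group alone.

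\begin{mainthm}\label{thmTransitive}
Let $M$ be a closed Riemannian manifold without conjugate points, of any dimension $n\geq 2$, whose fundamental group is Gromov hyperbolic. Then its geodesic flow is topologically transitive.
\end{mainthm}

The proof of Theorem \ref{thmTypical} adapts the pigeonhole step in an argument of Artigue, Carvalho, Cordeiro and Vieitez \cite[Lemma 2.1 and Theorem 2.5]{ACCV}, which originates in \cite{ACCV0}. They use compactness to find two pieces of orbit that are close at both ends and apart in between. Recurrence closes these pieces up, and shadowing then produces uncountably many orbits in one dynamical ball, which countable expansivity forbids. The proof of Theorem \ref{thmThree} resembles this argument in outline. Two asymptotic rays are almost closed up by a single deck transformation. We then use the gradient flow of its displacement function, following Croke and Schroeder \cite{CS}. This produces uncountably many geodesics with the same endpoints, one in each level of a difference of two limits of Busemann functions, and all made of critical points of that difference. To rule this out we use the sharp form of Sard's theorem due to Bates \cite{Bates}.

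Sard-type theorems have been applied to related objects before: by Mather \cite{Mather} and by Fathi, Figalli and Rifford \cite{FFR} to quotient Aubry sets in low dimension, and by Ivanov and Kapovitch \cite{IK} to the axes of a fixed deck transformation. The new step here is a connectedness statement for rays that need not be periodic. It holds in all dimensions, but the Sard theorem we need does not, and we do not solve Green's problem in full.

\begin{question}
Does Theorem \ref{thmThree} hold in dimension four and higher? Does item (2) hold for closed three-manifolds whose fundamental group is not hyperbolic?
\end{question}

\section{Definitions and Proofs}

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq2$ without conjugate points, $X$ is its universal cover and $G$ is the group of deck transformations. We write $SM$ and $SX$ for the unit tangent bundles, $\phi_t$ for the geodesic flow, $c_v$ for the geodesic with initial vector $v$, and $B(x,r)$ for closed balls. Geodesics have unit speed. Two distinct points $x,y\in X$ are joined by a unique geodesic, which is minimizing and depends smoothly on them. Its initial vector is
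$$V(x,y)=-\nabla d_y(x),\qquad\text{where } d_y=d(\cdot,y).$$

A vector $v\in SX$ is \emph{divergent} if
$$\lim_{t\to+\infty}d(c_v(t),c_w(t))=\infty$$
for every $w\in SX\setminus\{v\}$ with the same footpoint. This notion is $G$-invariant, so it passes to $SM$. The \emph{divergence property} means that all vectors are divergent. The \emph{uniform visibility axiom} asks that for every $\eps>0$ there be $L>0$ such that $|V(p,y)-V(p,y')|<\eps$ whenever the segment $[y,y']$ is at distance at least $L$ from $p$. The flow is \emph{topologically transitive} if for all non-empty open sets $O,O'\subset SM$ there is $t>0$ with $\phi_t(O)\cap O'\neq\emptyset$. Two rays $c_1,c_2$ are \emph{asymptotic} if $d(c_1(t),c_2(t))$ is bounded for $t\geq0$, and the \emph{Busemann function} of a ray $c$ is
$$b(x)=\lim_{t\to+\infty}\big(d(x,c(t))-t\big).$$

Next we turn to hyperbolicity. The group $G$ is \emph{Gromov hyperbolic} exactly when $X$ is, that is, when there is $\delta\geq0$ such that
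\begin{equation}\label{eqFour}
d(p,q)+d(x,y)\leq\max\{d(p,x)+d(q,y),\,d(p,y)+d(q,x)\}+2\delta
\end{equation}
for all $p,q,x,y\in X$. Put $(x|y)_p=\frac12(d(x,p)+d(y,p)-d(x,y))$. When $X$ is hyperbolic it has a metrizable compactification $X\cup\partial X$, each ray $c$ has an endpoint $c(\infty)\in\partial X$, and the following standard facts hold (see \cite[Chapter III.H]{BH}, \cite{CDP} and \cite{Gromov}).
\begin{itemize}
\item[(H1)] Suppose that $x_k\to\xi\in\partial X$, $y_k\to\eta\in\partial X$ and $(p_k)$ is bounded. Then $(x_k|y_k)_{p_k}$ tends to infinity if $\xi=\eta$ and is bounded otherwise. Moreover, $(x|y)_p-d(p,[x,y])$ is uniformly bounded.
\item[(H2)] If $v_k\to v$ in $SX$ and $t_k\to+\infty$, then $c_{v_k}(t_k)\to c_v(\infty)$. Also, $c_v(\infty)\neq c_{-v}(\infty)$.
\item[(H3)] Rays with the same endpoint are asymptotic. Rays $c_1,c_2$ with different endpoints satisfy $d(c_1(t),c_2(t))\to\infty$.
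\item[(H4)] If two bi-infinite quasi-geodesics are at finite Hausdorff distance, then this distance is bounded in terms of $\delta$ and the quasi-geodesic constants.
\item[(H5)] Given $\xi,\eta\in\partial X$, there are $\gamma_k\in G$ such that $\gamma_kx\to\xi$ and $\gamma_k^{-1}x\to\eta$ for all $x\in X$.
\end{itemize}
The last fact follows from the density in $\partial X\times\partial X$ of the pairs of fixed points of elements of $G$ \cite[\S 8.2]{Gromov}. It requires $G$ to be non-elementary, which holds because $X$ is diffeomorphic to $\R^n$ and so has one end.

The only differential estimate we need is the classical bound for solutions of the Riccati equation that are defined for all positive times.

\begin{lemma}[{\cite[\S 2]{Eb73}}]\label{lemHessian}
There is $K\geq1$ such that $\|\operatorname{Hess}d_y(x)\|\leq K$ whenever $d(x,y)\geq1$.
\end{lemma}

Lipschitz constants of vector fields will be measured along geodesics, using parallel transport. Let $\BB$ be the set of $C^1$ functions $b\colon X\to\R$ such that $|\nabla b|=1$ and $\nabla b$ is $K$-Lipschitz. By Lemma \ref{lemHessian} and the Arzel\`a--Ascoli theorem, $\BB$ contains all Busemann functions. A sequence in $\BB$ that is bounded at one point has a subsequence converging to an element of $\BB$, in the $C^1$ topology on compact sets. Each $b\in\BB$ is $1$-Lipschitz and grows with unit speed along the integral curves of $\nabla b$, so these curves are geodesics.

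The Hessian bound will be used through the following inequality, which says that a point that almost minimizes is almost critical.

\begin{lemma}\label{lemGradient}
Let $\psi$ be a function whose gradient is $2K$-Lipschitz on $B(x,1)$, and let $0<e\leq1$. If $\psi\geq\psi(x)-e$ on $B(x,1)$, then $|\nabla\psi(x)|\leq2K\sqrt e$.
\end{lemma}

\begin{proof}
Follow the geodesic from $x$ in the direction of $-\nabla\psi(x)$ for time $\sqrt e$. Taylor's formula gives $-e\leq-\sqrt e\,|\nabla\psi(x)|+Ke$, and $1+K\leq2K$.
\end{proof}

We now prepare the connecting step. For $\gamma\in G\setminus\{\mathrm{id}\}$, define the \emph{displacement function} and the \emph{stable length} by
$$\ell_\gamma(x)=d(x,\gamma x),\qquad |\gamma|=\lim_{m\to\infty}\frac{d(x,\gamma^mx)}{m}=\inf_{m\geq1}\frac{d(x,\gamma^mx)}{m}.$$
The number $|\gamma|$ does not depend on $x$, is invariant under conjugation, and is a lower bound for $\ell_\gamma$. A point where $\ell_\gamma$ is close to $|\gamma|$ plays the role of a periodic pseudo-orbit. The next lemma is a mountain pass argument of the kind used in \cite{CS} to connect the axes of $\gamma$, and we include its proof.

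\begin{lemma}\label{lemConnected}
For every $\gamma\in G\setminus\{\mathrm{id}\}$ and $a>0$, any two points of $\{\ell_\gamma<a\}$ are joined by a path in this set.
\end{lemma}

\begin{proof}
We may assume that the set is non-empty, so $a>|\gamma|$. Since $\gamma$ has no fixed points, $\ell_\gamma$ is smooth, and
$$\nabla\ell_\gamma(x)=-V(x,\gamma x)-V(x,\gamma^{-1}x).$$
If $x$ is a critical point, the segments $[\gamma^mx,\gamma^{m+1}x]$ fit together into a geodesic. Geodesics are minimizing, so $d(x,\gamma^mx)=m\ell_\gamma(x)$ for $m\geq1$. Thus $|\gamma|$ is the only possible critical value.

We claim that $|\nabla\ell_\gamma|$ has a positive lower bound on $\{a\leq\ell_\gamma\leq a'\}$, for every $a'\geq a$. Otherwise there are points $x_k$ in this set with $|\nabla\ell_\gamma(x_k)|\to0$. After passing to a subsequence, there are $g_k\in G$ such that $g_kx_k$ converges to a point $x$. The element $g_k\gamma g_k^{-1}$ moves $g_kx_k$ by at most $a'$, so along a further subsequence it equals a fixed $\gamma'\in G$. Then $x$ is a critical point of $\ell_{\gamma'}$ with value at least $a>|\gamma'|$, which is impossible.

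Join the two given points by any path, and choose $a'\geq a$ bounding $\ell_\gamma$ on it. The field $-\nabla\ell_\gamma$ is bounded, hence complete, and by the claim its flow carries the whole path into $\{\ell_\gamma<a\}$ in finite time. The resulting path, together with the trajectories of its endpoints, is the one we want.
\end{proof}

We will apply this to elements of larger and larger stable length, and the paths must stay in a fixed ball. Hyperbolicity provides this control.

\begin{lemma}\label{lemLocal}
Suppose that $X$ is Gromov hyperbolic.
\begin{enumerate}
\item For all $\gamma\in G\setminus\{\mathrm{id}\}$ and $x\in X$ we have
$$|\gamma|\geq\ell_\gamma(x)-2(\gamma^{-1}x|\gamma x)_x-2\delta.$$
\item For every $A>0$ there is $\rho>0$ with the following property. If $|\gamma|\geq2A$, $a\leq|\gamma|+A$, and $x,x'\in\{\ell_\gamma<a\}$ satisfy $d(x,x')\leq A$, then $x$ and $x'$ are joined by a path in $\{\ell_\gamma<a\}\cap B(x,\rho)$.
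\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is well known (compare \cite[Chapter 9]{CDP}). Put $a_m=d(x,\gamma^mx)$. The right-hand side equals $\lambda=a_2-a_1-2\delta$, and we may assume that $\lambda>0$. Applying \eqref{eqFour} to $x$, $\gamma^2x$, $\gamma x$ and $\gamma^{m+1}x$ gives
$$\max\{a_{m-1},a_{m+1}\}\geq a_m+\lambda\qquad\text{for } m\geq1.$$
Since $a_0\leq a_1$, induction shows that $a_{m+1}\geq a_m+\lambda$ for all $m\geq1$. Hence $|\gamma|\geq\lambda$.

We prove (2). For $z\in\{\ell_\gamma<a\}$, let $L_z\colon\R\to X$ be the broken geodesic through the points $\gamma^mz$, $m\in\Z$, parametrized by arc length with $L_z(0)=z$. The point $L_z(t)$ depends continuously on $(z,t)$. Since $\gamma L_z(t)=L_z(t+\ell_\gamma(z))$, we have
\begin{equation}\label{eqSlide}
\ell_\gamma(L_z(t))\leq\ell_\gamma(z)<a\qquad\text{for all } t\in\R.
\end{equation}

An arc of $L_z$ made of $m$ complete segments has length at most $m(|\gamma|+A)$, and its endpoints are at distance at least $m|\gamma|$. So its length exceeds the distance between its endpoints by at most $mA$, and by the triangle inequality the same is true of each of its subarcs. An arc of length $\sigma$ is contained in at most $\sigma/\ell_\gamma(z)+2$ consecutive segments, and $\ell_\gamma(z)\geq2A$. Therefore
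\begin{equation}\label{eqQuasi}
\tfrac12|t-t'|-2A\leq d(L_z(t),L_z(t'))\leq|t-t'|.
\end{equation}
The curves $L_z$ and $L_x$ are at finite Hausdorff distance, since both are periodic under $\gamma$. By (H4) there is $\rho_0>A$, depending only on $A$ and $\delta$, such that
$$I(z)=\{t\in\R:d(L_z(t),x)<\rho_0\}$$
is non-empty. By \eqref{eqQuasi}, its diameter is at most $4\rho_0+4A$. Note that $0\in I(x)$ and $0\in I(x')$.

Lemma \ref{lemConnected} gives a path $z(s)$, $s\in[0,1]$, from $x$ to $x'$ in $\{\ell_\gamma<a\}$. A number that belongs to $I(z(s_0))$ also belongs to $I(z(s))$ for $s$ near $s_0$. A partition of unity therefore gives a continuous function $\tau$ with $\tau(0)=\tau(1)=0$ such that $\tau(s)$ lies in the convex hull of $I(z(s))$. The path $s\mapsto L_{z(s)}(\tau(s))$ joins $x$ to $x'$, lies in $\{\ell_\gamma<a\}$ by \eqref{eqSlide}, and stays within distance $\rho=5\rho_0+4A$ of $x$.
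\end{proof}

The next proposition is the heart of Theorem \ref{thmThree}, and it holds in every dimension. Seen from two suitable distant times, a pair of asymptotic rays and their Busemann functions look almost the same, so one deck transformation almost closes both rays. Lemma \ref{lemLocal} connects the two loops through loops that are hardly longer. Along each of these, both Busemann functions decrease at almost the maximal rate, which forces their gradients to almost agree.

\begin{proposition}\label{propCritical}
Suppose that $X$ is Gromov hyperbolic and contains two asymptotic rays whose Busemann functions do not differ by a constant. Then there are $B_1,B_2\in\BB$, numbers $\alpha<\beta$ and distinct points $\xi^-,\xi^+\in\partial X$ with the following property. For every $s\in(\alpha,\beta)$ there is a geodesic from $\xi^-$ to $\xi^+$ that is an integral curve of both $-\nabla B_1$ and $-\nabla B_2$, and along which $B_1-B_2=s$.
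\end{proposition}

\begin{proof}
Let $c_1,c_2$ be the rays, with $d(c_1(t),c_2(t))\leq R$ for $t\geq0$. Let $b_1,b_2$ be their Busemann functions and put $u=b_1-b_2$. Since $b_2$ is $1$-Lipschitz, the function
$$u(c_1(t))=-t-b_2(c_1(t))$$
is non-increasing and bounded below by $-R$. Call its limit $\alpha$. For every $z\in X$,
$$b_2(z)\leq d(z,c_1(t))+b_2(c_1(t))=d(z,c_1(t))-t-u(c_1(t)),$$
and letting $t\to\infty$ gives $u(z)\geq\alpha$. Exchanging the rays, we see that $\beta=\lim u(c_2(t))$ exists and that $u\leq\beta$. As $u$ is not constant, $\alpha<\beta$.

We first close up the rays. By compactness of $M$ there are $t_k\to\infty$ and $g_k\in G$ such that, for $i=1,2$, the vectors $v_i^k=dg_k(c_i'(t_k))$ converge to some $v_i\in SX$. Denote the footpoints of $v_i^k$ and $v_i$ by $x_i^k$ and $x_i$, so that $d(x_1,x_2)\leq R$. The function
$$b_i^k=b_i\circ g_k^{-1}+t_k$$
belongs to $\BB$ and vanishes at $x_i^k$. Passing to a subsequence, we may assume that $b_i^k\to B_i\in\BB$ in the $C^1$ topology on compact sets, and that $T_k=t_{k+1}-t_k\to\infty$. The function $U=B_1-B_2$ satisfies
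$$U(x_1)=\lim u(c_1(t_k))=\alpha,\qquad U(x_2)=\lim u(c_2(t_k))=\beta.$$
Let $\gamma_k=g_kg_{k+1}^{-1}$. Directly from the definitions,
\begin{equation}\label{eqShift}
b_i^k\circ\gamma_k=b_i^{k+1}-T_k
\end{equation}
and
\begin{equation}\label{eqEnds}
\gamma_kx_i^{k+1}=c_{v_i^k}(T_k),\qquad \gamma_k^{-1}x_i^{k}=c_{v_i^{k+1}}(-T_k).
\end{equation}
In particular, $\gamma_k\neq\mathrm{id}$ for large $k$, and there are positive numbers $e_k\to0$ such that
\begin{equation}\label{eqAlmost}
|\ell_{\gamma_k}(x_i)-T_k|<e_k\qquad\text{for } i=1,2.
\end{equation}

Next we connect $x_1$ to $x_2$. Put $\xi^\pm=c_{\pm v_1}(\infty)$. By \eqref{eqEnds} and (H2), we have $\gamma_k^{\pm1}x_1\to\xi^\pm$ and $\xi^-\neq\xi^+$. By (H1), the products $(\gamma_k^{-1}x_1|\gamma_kx_1)_{x_1}$ are bounded. Item (1) of Lemma \ref{lemLocal} and \eqref{eqAlmost} then give $A\geq\max\{R,1\}$ such that, for all large $k$,
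$$T_k+e_k\leq|\gamma_k|+A\qquad\text{and}\qquad|\gamma_k|\geq2A.$$
By item (2) of that lemma there are $\rho>0$, independent of $k$, and paths $P_k$ from $x_1$ to $x_2$ such that
$$P_k\subset\{\ell_{\gamma_k}<T_k+e_k\}\cap B(x_1,\rho).$$

We now estimate the gradients along $P_k$. Fix $z\in P_k$ and $i\in\{1,2\}$, and consider
\begin{align*}
\psi(p)&=d(p,\gamma_kz)-b_i^k(p)+b_i^k(\gamma_kz),\\
\chi(p)&=d(p,\gamma_k^{-1}z)+b_i^{k+1}(p)-b_i^{k+1}(\gamma_k^{-1}z).
\end{align*}
Both functions are non-negative, because elements of $\BB$ are $1$-Lipschitz. By \eqref{eqShift},
$$\psi(z)=\chi(z)=\ell_{\gamma_k}(z)-T_k+b_i^{k+1}(z)-b_i^k(z)\leq e_k',$$
where
$$e_k'=e_k+\max_{j=1,2}\ \max_{B(x_1,\rho)}|b_j^{k+1}-b_j^k|\longrightarrow0.$$
Since $\ell_{\gamma_k}(z)\geq|\gamma_k|\geq2$, the gradients of $\psi$ and $\chi$ are $2K$-Lipschitz on $B(z,1)$. For large $k$, Lemma \ref{lemGradient} gives
\begin{equation}\label{eqAligned}
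\begin{aligned}
|V(z,\gamma_kz)+\nabla b_i^k(z)|&\leq2K\sqrt{e_k'},\\
|V(z,\gamma_k^{-1}z)-\nabla b_i^{k+1}(z)|&\leq2K\sqrt{e_k'}.
\end{aligned}
\end{equation}

Finally, let $s\in(\alpha,\beta)$. By the intermediate value theorem there is $z_k\in P_k$ with $U(z_k)=s$. Along a subsequence, $z_k$ converges to a point $z$ with $U(z)=s$. The first line of \eqref{eqAligned}, used for both values of $i$, shows that along this subsequence $V(z_k,\gamma_kz_k)$ converges to
$$v=-\nabla B_1(z)=-\nabla B_2(z).$$
The second line shows that $V(z_k,\gamma_k^{-1}z_k)\to-v$. The integral curves of $-\nabla B_1$ and $-\nabla B_2$ through $z$ are geodesics with initial vector $v$, so both equal $c_v$, and $U=s$ along $c_v$. The points $\gamma_k^{\pm1}z_k$ lie within distance $\rho$ of $\gamma_k^{\pm1}x_1$, so they converge to $\xi^\pm$. By (H2), $c_{\pm v}(\infty)=\xi^\pm$.
\end{proof}

Thus $B_1-B_2$ has a whole interval of critical values. In dimension three this is excluded by the following special case of a theorem of Bates, whose proof is short enough to include.

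\begin{lemma}[\cite{Bates}]\label{lemSard}
Let $D\subset\R^2$ be an open disc and let $F\colon D\to\R$ have Lipschitz gradient. Then the critical values of $F$ have Lebesgue measure zero.
\end{lemma}

\begin{proof}
Let $Z$ be the critical set. There is $C>0$ such that $|F(y)-F(x)|\leq C|y-x|^2$ for $x\in Z$ and $y\in D$. Hence $F$ maps subsets of $Z$ of zero area to sets of zero length. If $x\in Z$ is a Lebesgue density point of $Z$, then $\operatorname{dist}(y,Z)=o(|y-x|)$, and so $|\nabla F(y)|=o(|y-x|)$ as $y\to x$. The oscillation of $F$ on the disc of radius $r$ about $x$ is therefore $o(r^2)$.

Given $\eps>0$, Vitali's theorem covers $Z$, up to a set of zero area, by disjoint discs in $D$ with radii $r_j$ on which $F$ has oscillation at most $\eps r_j^2$. The measure of $F(Z)$ is then at most $\eps\sum r_j^2\leq\eps\operatorname{area}(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmThree}]
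Suppose that (1) fails. Take $B_1,B_2,\alpha,\beta$ from Proposition \ref{propCritical} and put $U=B_1-B_2$. Through each $x\in X$ choose a small smoothly embedded closed two-dimensional disc transverse to $\nabla B_1$, with $x$ in its interior. Every integral curve of $\nabla B_1$ that passes close enough to $x$ meets the interior of this disc. So there are countably many such discs $D_m$ whose interiors meet every integral curve.

For $s\in(\alpha,\beta)$, the geodesic given by Proposition \ref{propCritical} meets the interior of some $D_m$, at a point where $U=s$ and $\nabla U=0$. Thus $s$ is a critical value of the restriction of $U$ to the interior of $D_m$. In smooth coordinates each of these restrictions has Lipschitz gradient. By Lemma \ref{lemSard}, the interval $(\alpha,\beta)$ is covered by countably many null sets. This contradiction proves (1).

Let $v,w\in SX$ have the same footpoint $x$, and suppose that $d(c_v(t),c_w(t))$ does not tend to infinity. By (H3) the two rays are asymptotic, so by (1) their Busemann functions have the same gradient at $x$. These gradients are $-v$ and $-w$. Hence $v=w$, which proves (2).

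The implication from (2) to (3) is known \cite{Eb72,Ru03}, and we recall the argument. If (3) fails, there are $\eps>0$ and points $p_k,y_k,y_k'$ with
$$d(p_k,[y_k,y_k'])\to\infty\qquad\text{and}\qquad|V(p_k,y_k)-V(p_k,y_k')|\geq\eps.$$
After applying elements of $G$ and passing to a subsequence, these vectors converge to distinct vectors $v,w$ with the same footpoint. By (H2) and (H1), $c_v(\infty)=c_w(\infty)$. By (H3), this contradicts (2).
\end{proof}

\begin{remark}
The dimension was used only through Lemma \ref{lemSard}. That lemma is false for functions of three variables, even of class $C^2$, by Whitney's examples \cite{Whitney}. We do not know whether such functions can arise from Busemann functions of a metric without conjugate points.
\end{remark}

In higher dimensions, Proposition \ref{propCritical} still shows that a counterexample must contain a large family of geodesics with the same endpoints. The \emph{strip} of two distinct points of $\partial X$ is the union of the geodesics joining them. It is the analogue of a dynamical ball, and the hypothesis below holds in particular when each strip consists of countably many geodesics.

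\begin{proposition}\label{propStrips}
If $X$ is Gromov hyperbolic and every strip has zero three-dimensional Hausdorff measure, then the conclusions of Theorem \ref{thmThree} hold, whatever the dimension of $M$.
\end{proposition}

\begin{proof}
It is enough to prove (1). If it fails, apply Proposition \ref{propCritical}, put $U=B_1-B_2$, and let $E$ be the set of critical points of $U$ in the strip of $\xi^-$ and $\xi^+$. By Eilenberg's coarea inequality, there is $t\in\R$ such that $E_t=E\cap\{B_1=t\}$ has zero two-dimensional Hausdorff measure. Since $|U(x)-U(y)|\leq K\,d(x,y)^2$ on $E$, the set $U(E_t)$ has zero length. But every integral curve of $\nabla B_1$ crosses $\{B_1=t\}$, so $U(E_t)$ contains $(\alpha,\beta)$, a contradiction.
\end{proof}

We come to Theorem \ref{thmTypical}, for which hyperbolicity is not assumed. Here we count the geodesic segments that leave a given geodesic at a definite angle and later come back near it.

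\begin{definition}
Let $c$ be a geodesic of $X$, $R>0$ and $0<\theta\leq1$. A pair of times $(s,t)$ with $t-s\geq R+2$ is an \emph{$(R,\theta)$-link} of $c$ if there is $y\in B(c(t),R)$ such that $|V(c(s),y)-c'(s)|\geq\theta$.
\end{definition}

As in the proof of \cite[Theorem 2.5]{ACCV}, we apply the pigeonhole principle at the far end. If many links end at the same time, then many of them are realized by almost the same point $y$. Each of these wastes a definite amount of length on the way to $y$, and the total waste is bounded.

\begin{lemma}\label{lemLinks}
For all $R>0$ and $0<\theta\leq1$ there is $N>0$ such that, for every geodesic $c$ and every $t\in\R$, there are at most $N$ integers $j$ for which $(t-j,t)$ is an $(R,\theta)$-link of $c$.
\end{lemma}

\begin{proof}
Let $r=\theta^2/(32K^2)$. Suppose that $d(y,y')\leq r$ and that $x$ is at distance at least $2$ from both points. Since $|d_y-d_{y'}|\leq r$, Lemmas \ref{lemHessian} and \ref{lemGradient} give
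\begin{equation}\label{eqHolder}
|V(x,y)-V(x,y')|\leq2K\sqrt{2r}=\theta/2.
\end{equation}
By compactness of $M$, the ball $B(c(t),R)$ has an $r$-dense subset $Y$ with at most $N_0$ points, where $N_0$ does not depend on $c$ or $t$.

For $y\in Y$ and $s\leq t-R-2$, put $h_y(s)=d(c(s),y)+s$. Then
$$|h_y(s)-t|\leq R,\qquad h_y'(s)=\tfrac12|V(c(s),y)-c'(s)|^2\geq0,\qquad|h_y''(s)|\leq K.$$
If $(t-j,t)$ is a link, then \eqref{eqHolder} gives $y\in Y$ with $h_y'(t-j)\geq\theta^2/8$. Put $\tau=\theta^2/(16K)<1$. We have $h_y'\geq\theta^2/16$ on $[t-j-\tau,t-j]$, so $h_y$ increases by at least $\theta^4/(256K)$ on this interval. The intervals for different $j$ are disjoint, and the total increase of $h_y$ is at most $2R$. Each $y\in Y$ thus accounts for at most $512KR/\theta^4$ integers, and we can take $N=512KRN_0/\theta^4$.
\end{proof}

Invariance of the measure turns this bound on links with a common end into a bound on links with a common beginning.

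\begin{proof}[Proof of Theorem \ref{thmTypical}]
Let $\mu$ be an invariant probability measure, and fix $R$ and $\theta$. For $j\in\N$, let $E_j\subset SM$ be the closed set of vectors whose lifted geodesics have $(0,j)$ as an $(R,\theta)$-link. Lemma \ref{lemLinks} says that
$$\sum_{j}\mathbf 1_{E_j}(\phi_{-j}v)\leq N\qquad\text{for every } v\in SM.$$
Integrating, we get $\sum_j\mu(E_j)\leq N$. By the Borel--Cantelli lemma, $\mu$-almost every vector lies in only finitely many of the sets $E_j$. We can require this simultaneously for all $R\in\N$ and all $\theta\in\{1,\frac12,\frac13,\dots\}$.

Let $v\in SX$ be a lift of such a vector. If $v$ is not divergent, there are $w\neq v$ with the same footpoint, $R\in\N$ and $t_k\to\infty$ such that $d(c_v(t_k),c_w(t_k))\leq R-1$. Choose $\theta\leq|v-w|$ in the list above. The points $y=c_w(t_k)$ show that $(0,\lfloor t_k\rfloor)$ is an $(R,\theta)$-link of $c_v$ for all large $k$, a contradiction. Density follows by taking $\mu$ to be the Liouville measure, which is positive on non-empty open sets.
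\end{proof}

The last proof is the classical duality argument for transitivity (compare \cite{Eb72}). It needs divergence at only two vectors, and Theorem \ref{thmTypical} lets us choose them.

\begin{proof}[Proof of Theorem \ref{thmTransitive}]
First let $v\in SX$ be divergent, with footpoint $x$, and let $y_k\in X$ converge to $c_v(\infty)$. By (H2) and (H3), every accumulation point of $V(x,y_k)$ defines a ray from $x$ asymptotic to $c_v$. Hence $V(x,y_k)\to v$.

Now let $O,O'\subset SM$ be non-empty and open. By Theorem \ref{thmTypical} there are $v,w\in SX$, projecting into $O$ and $O'$ respectively, such that $v$ and $-w$ are divergent. Let $x$ and $y$ be their footpoints. By (H5) there are $\gamma_k\in G$ with $\gamma_ky\to c_v(\infty)$ and $\gamma_k^{-1}x\to c_{-w}(\infty)$. The first paragraph gives
$$v_k=V(x,\gamma_ky)\to v\qquad\text{and}\qquad w_k=-V(y,\gamma_k^{-1}x)\to w.$$
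If $T_k=d(x,\gamma_ky)$, then $\phi_{T_k}(v_k)=d\gamma_k(w_k)$. Projecting to $SM$, we obtain $\phi_{T_k}(O)\cap O'\neq\emptyset$ for all large $k$.
\end{proof}

\begin{question}
Is the geodesic flow in Theorem \ref{thmTransitive} topologically mixing in every dimension?
\end{question}

\begin{example}
We describe the simplest configuration that Lemma \ref{lemConnected} rules out. It shows that two non-divergent minimizing rays can coexist with all the regularity used in Lemma \ref{lemSard}. On $\R^2$ consider the complete metric
$$dr^2+\frac{dy^2}{1-w(r)^2},\qquad\text{where } w(r)=\frac{1-r^2}{2+r^4}.$$
This is the universal cover of a cylinder with two equal necks, at $r=\pm1$. The functions
$$b_\pm(r,y)=-y+\int_0^r\operatorname{sign}(\sigma\mp1)\,|w(\sigma)|\,d\sigma$$
have Lipschitz gradients of norm one. The integral curves of $-\nabla b_+$ and $-\nabla b_-$ starting at the origin are distinct minimizing rays. They are exchanged by the reflection $r\mapsto-r$ and stay in $\{|r|<1\}$, so they remain at distance less than $2$.

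The difference $b_+-b_-$ is bounded and not constant, but it has only two critical values. The argument of Proposition \ref{propCritical} breaks down at the connecting step. Indeed, if $\gamma$ is the translation by $T>0$ in the variable $y$, then $\ell_\gamma\geq T$, with equality exactly on the lines $r=\pm1$. For $a$ slightly larger than $T$, the set $\{\ell_\gamma<a\}$ contains these two lines and misses the line $r=0$, so it is disconnected. The line $r=0$ is a geodesic along which the curvature is a positive constant, and so it has conjugate points.
\end{example}

\end{document}
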